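\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\co}{co}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ev}{ev}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
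\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fI}{\mathfrak{i}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\no}[1]{{:}\,#1\,{:}}

\title{The noetherian property for twisted commutative algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finitely generated twisted commutative algebra over a field of characteristic zero is noetherian. Consequently, every closed subvariety of a polynomial functor has equations and syzygies of bounded degree, and the analogs of the upwards Brauer category for tensors of any order are noetherian. The proof combines an induction on the order of an equation with estimates in Fock space that do not depend on the number of variables.
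\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A {\bf twisted commutative algebra} (tca) in characteristic zero is a commutative algebra with an action of $\GL_\infty$ under which it is a polynomial representation \cite{expos}. Ideals and modules are equivariant, and finite generation means generation by finitely many orbits. These algebras govern spaces of tensors of large dimension, and also the upwards halves of many diagram categories. For instance, Sam and Snowden \cite{brauer} deduce that the Brauer category is noetherian from the same property of $\Sym(\Sym^2 \bC^\infty)$. The basic open problem about tca's has been whether Hilbert's basis theorem holds for all of them. We show that it does.

\subsection{Main results}

\begin{theorem} \label{thm:main}
Let $P$ be a finite length polynomial representation of $\GL_\infty$ over a field of characteristic zero. Then every submodule of a finitely generated $\Sym(P)$-module is finitely generated. The same holds for the superalgebra $\Sym(P) \otimes \bigwedge(P')$, if $P'$ also has finite length.
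\end{theorem}

Thus every finitely generated tca is noetherian. We record a geometric consequence and a categorical one.

\begin{corollary} \label{cor:syz}
Let $P$ be a finite length polynomial functor with $P(0)=0$, and let $X(V) \subset P(V)^*$ be a closed subscheme that is functorial in $V$. For each $a$, the $a$th syzygies of the coordinate ring of $X(V)$ are generated in degrees bounded independently of $V$. In particular, so is the ideal of $X(V)$.
\end{corollary}

This applies to the closure of the locus of forms of degree $d$ and strength at most $r$, and to the analogous loci for slice rank and partition rank, for all $d$ and $r$.

\begin{corollary} \label{cor:cat}
Over a field of characteristic zero, the following categories are locally noetherian:
\begin{enumerate}
\item[(a)] For any $d$, representations of the category of finite sets in which a morphism is an injection together with a partition of the complement of its image into blocks of size $d$.
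\item[(b)] Modules over any Lie superalgebra of finite length in polynomial representations.
\item[(c)] Representations of any triangular category whose upwards category has one of the above as its module category.
\end{enumerate}
\end{corollary}

The case $d=2$ of (a) is the upwards Brauer category.

\subsection{The proof}

Suppose a module is annihilated by an equation of order $\delta$ in the variables of highest degree. Away from the locus where those variables vanish, it satisfies an equation of order $\delta-1$. By induction, we can therefore assume that the theorem holds on the punctured cone. The problem is to pass from the punctured cone to the cone. In finitely many variables one would use Serre vanishing, but the projective spaces that occur here have infinite cohomological dimension.

We use positivity instead. Suppose a matrix $G$ has new syzygies in arbitrarily large degrees. Choose them orthogonal to the old ones, for an inner product derived from that of Fock space. The rule for commuting multiplication operators past their adjoints does not involve the number of variables, and so we can rescale these syzygies and pass to a limit. The limit lives over a space that parametrizes limits of translates of $G$. The inductive hypothesis lets us construct this space so that the cokernel of $G$ is flat at the relevant points. When the limiting matrix is homogeneous, flatness says that the limiting syzygy is an old one, which is a contradiction. The inhomogeneous case is reduced to the homogeneous one by a second induction.

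\subsection{Relation to previous work}

\subsubsection{Noetherianity}
Theorem~\ref{thm:main} was known for tca's generated in degree one, and more generally for bounded tca's \cite{delta,fimodule}. Nagpal, Sam and Snowden proved it for several algebras generated in degree two \cite{NSS1,NSS2}. Draisma \cite{draisma} proved the topological version in all degrees, and Snowden \cite{spectrum} extended this to the spectrum of equivariant primes. Ganapathy \cite{ganapathy} showed that the statement for $\GL$-algebras fails in characteristic two.

\subsubsection{Algebraic methods}
We use Draisma's theorem, and our induction follows his idea of shifting and differentiating an equation. Lemma~\ref{lem:nil} comes from \cite{spectrum}. Proposition~\ref{prop:min} extends the shift theorem of \cite{beyond} (see also \cite{BDES}) to algebras with nilpotents. The d\'evissage in Proposition~\ref{prop:infty} is modeled on \cite{NSS1,symu1}. Section~\ref{s:flat} is a form of flattening by blow-up \cite{RG}, with uniformity obtained from ultraproducts as in \cite{DS}.

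\subsubsection{Analytic methods}
The identity \eqref{eq:wick} is Wick's formula, or the isometry theorem of Newman and Shapiro \cite{NS}. Proving estimates by induction on limit representations is a method of Helffer and Nourrigat \cite{HN}. Limits of translated and rescaled ideals also appear in the recent proofs of the Arveson--Douglas conjecture by Bruce and Dor-On \cite{BD} and by Ding, Fang and Tang \cite{DFT}. Those papers concern a fixed finite number of variables, and we do not use their results.

\subsection{Open problems}

Our proof is not effective, and it would be interesting to have explicit bounds in Corollary~\ref{cor:syz}. The theorem also does not decide whether the upwards partition category is noetherian, a question raised in \cite{brauer}, since the relevant algebra is not finitely generated.

\subsection{Outline}

In \S\ref{s:gen} we prove generic freeness results. In \S\ref{s:ind} we set up the induction, and in \S\ref{s:flat} we construct the flat family. In \S\ref{s:wick} we develop the operator calculus, which we apply to syzygies in \S\ref{s:syz}. The proof is completed in \S\ref{s:proof}.

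\section{Generic freeness} \label{s:gen}

\subsection{Conventions}

We work over $\bC$ until \S\ref{ss:end}. A {\bf space} is a finite dimensional super vector space. A {\bf functor} is a direct sum of Schur functors and their parity shifts. Functors and even maps form a semisimple symmetric tensor category, and functors can be evaluated on spaces. The non-zero values of the Schur functors on $U$ are irreducible, pairwise non-isomorphic $\fgl(U)$-modules \cite[\S 3.2]{CW}. Thus if $\langle m \rangle$ is the subfunctor generated by a homogeneous element $m \in M(U)$, then $\langle m \rangle(U)$ is the $\fgl(U)$-module generated by $m$.

From now on a tca is a commutative algebra in this category, so it may have odd generators. A {\bf free} module over a tca $R$ is one of the form $E \otimes R$; these are projective. A {\bf row} is a map $W \to R$ with $W$ of finite length. We often identify a row with its image. We say that $R$ is a {\bf domain} if a product of non-zero rows is non-zero, and define prime and radical ideals accordingly. A module over a domain is {\bf torsion} if each of its finite length subfunctors is killed by a non-zero row. A statement holds {\bf generically} if it holds modulo torsion modules. A submodule is {\bf saturated} if the quotient is torsion-free. A {\bf point} of $R$ is a homomorphism $R(U) \to \bC$, which we extend by zero to any larger space $U \oplus V$.

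The {\bf shift} of a functor $M$ is $(\Sh_U M)(V)=M(U \oplus V)$. We write $D_W$ for the right adjoint of $W \otimes -$. Thus $(D_WM)(V)$ is the space of maps $W(U) \to M(U \oplus V)$ that are natural in $U$. The functor $D_W$ is exact. If $M$ is a finitely generated module over a finitely generated tca and $W$ has finite length, then $D_WM$ is finitely generated.

For a map $g \colon W \to E \otimes N$, let $\co(g)$ be the smallest subfunctor of $N$ such that $g$ lands in $E \otimes \co(g)$.

\begin{lemma} \label{lem:pol}
The space $\co(g)(U)$ is spanned by the coefficients of the maps $W(U \oplus V) \to E(V) \otimes N(U)$ induced by $g$, as $V$ varies.
\end{lemma}

\begin{proof}
These coefficients span a subfunctor of $\co(g)$. We recover $g$ on $W(U)$ by taking $V=U$ and precomposing with the diagonal.
\end{proof}

\subsection{Nilpotents}

\begin{lemma} \label{lem:nil}
Let $R$ be a tca and let $M$ be an $R$-module.
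\begin{enumerate}
\item[(a)] A row $W$ of degree $\le e$ is nilpotent if every weight vector of $W(\bC^{e|e})$ is.
\item[(b)] If $m \in M(U)$ is killed by a power of an even element $h \in R(U)$, then $\langle h^N \rangle \langle m \rangle=0$ for some $N$.
\item[(c)] Suppose $R$ is a domain and $M$ is torsion-free. The nilradical of $R(U)$ is prime, and even elements outside it are non-zerodivisors on $M(U)$. For any $P$, the algebra $R \otimes \Sym(P)$ is a domain, over which $M \otimes \Sym(P)$ is torsion-free.
\item[(d)] If $R$ is finitely generated, its radical ideals satisfy the ascending chain condition.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We can assume $W$ is a quotient of the $e$th tensor power, up to parity. By polarization, there is an $N$ such that a product of $N$ generators vanishes once each of the $e$ tensor positions is symmetrized or antisymmetrized across the factors. For $n>(N'-1)^2$, every partition of $n$ has a row or column of length $N'$. So the identity of $\bC[\mathfrak{S}_n]$ lies in the one-sided ideal generated by the symmetrizers and antisymmetrizers of subsets of size $N'$. Apply this to the first position in a long product, then to the second position within the resulting subsets, and so on. We find that the product vanishes.

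(b) The $h$-power torsion in $M(U \oplus U)$ is stable under $\fgl(U \oplus U)$. It therefore contains the copy of $m$ supported on the second summand. A relation between elements with disjoint supports gives the same relation between the subfunctors they generate.

(c) The first sentence follows from (b). For the second, evaluate a row and a subfunctor that it kills on complementary spaces. The variables of $\Sym(P)$ that occur are disjoint, so the coefficients multiply to zero.

(d) By (a), a radical ideal is determined by its points. If $R$ is a quotient of $\Sym(P)$, the points on $V \otimes \bC^{1|1}$ form a closed subfunctor of the dual of the even part of $P(V \otimes \bC^{1|1})$. Draisma's theorem \cite{draisma} states that closed subfunctors of a finite length polynomial functor satisfy the descending chain condition.
\end{proof}

\subsection{Minimal presentations}

\begin{proposition} \label{prop:min}
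Let $\fp$ be a prime of a tca $R$, and let $M$ be a finitely generated $R$-module. There is an even $h \in R(U)$, not nilpotent modulo $\fp$, with the following property. Writing $(-)'$ for $\Sh_U(-)[1/h]$, there is a surjection $E \otimes R' \to M'$, with $E$ of finite length, whose kernel lies in $E \otimes \fp'$.
\end{proposition}

\begin{proof}
Consider all $U$, $h$ and surjections as in the statement, with arbitrary kernel $K$. Write $E=E_1 \oplus E_2$ so that the $E_2$-components of $K$ have coefficients that are nilpotent modulo $\fp'$. Make these choices so as to minimize first the degree of $E_1$, and then the length of its top degree part.

Suppose $E_1 \ne 0$, and let $E_0$ be an irreducible summand of top degree. We cannot move $E_0$ to $E_2$, so some coefficient of the $E_0$-component of $K$ is not nilpotent modulo $\fp'$. By Lemmas~\ref{lem:pol} and~\ref{lem:nil}(a), after a further shift there is a map $E_0 \to K$ whose $E_0$-component is multiplication by an element of degree zero that is not nilpotent modulo $\fp$. After inverting this element we can delete $E_0$ from the shifted generators. All other summands introduced by shifting $E_1$ have smaller degree, so this contradicts minimality. Hence $E_1=0$.

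Now reduce modulo $\fp$, and let $I(V) \subset R(U \oplus V)[1/h]$ be the ideal generated by the coefficients of $K(V)$. It consists of nilpotents. An element of $\fgl(U \oplus V)$ acts on $M'(V)$ compatibly with a derivation of the ring. We can lift this action to the free module, and the lift preserves $K(V)$. It follows that $I(V)$ is stable under $\fgl(U \oplus V)$. If $I \ne 0$, then $I(V)$ contains $W(U \oplus V)$ for some non-zero row $W$ and all large $V$. This contradicts Lemma~\ref{lem:nil}(a).
\end{proof}

\subsection{Splittings} \label{ss:split}

Let $K$ be a submodule of a finitely generated free module $F=E \otimes R$. A {\bf splitting} of $K$ is a row $b \colon W \to R$ and a map $\sigma \colon W \otimes F \to K$ that restricts to multiplication by $b$ on $W \otimes K$. An even element $w \in W(U)$ then gives a map $\pi \colon \Sh_U F \to \Sh_U K$ that restricts to multiplication by $h=b(w)$. Conversely, such a pair $(h,\pi)$ comes from a splitting: take $W$ to be the subfunctor it generates in $U \mapsto R(U) \oplus \Hom(E, \Sh_U K)$.

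\begin{corollary} \label{cor:split}
If $R$ is a domain then $K$ has a splitting with $b \ne 0$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:min} to $F/K$ with $\fp=0$. Then $K'$ is a summand of $F'$, and we clear denominators in a projection.
\end{proof}

In particular $K$ is generically finitely generated. Also, multiplication by $b$ on $F/K$ factors through the map $b-\sigma \colon W \otimes F/K \to F$, which is non-zero unless $F/K$ is torsion. Call a map from $\Sh_U R$ to a domain $R'$ {\bf generic} if $\Sh_U W$ has non-zero image for each non-zero row $W$. The factorization shows that base change $M \mapsto \Sh_U M \otimes_{\Sh_U R} R'$ along a generic map is generically exact and faithful. Examples are an inclusion of domains, and the quotient of $\Sh_U R$ by its nilpotent rows.

\subsection{Valuations}

A {\bf valuation} on a tca $S$ assigns to each non-zero row an element of an ordered abelian group $\Gamma$, such that $v(W+W')=\min(v(W),v(W'))$ and $v(WW')=v(W)+v(W')$. Writing $\varpi^\gamma$ for the basis of the group ring, put
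\[
S^\circ=\bigoplus_\gamma S_{\ge \gamma}\varpi^{-\gamma} \subset S[\Gamma], \qquad \fm=\bigoplus_\gamma S_{>\gamma}\varpi^{-\gamma}, \qquad \overline{S}=S^\circ/\fm.
\]
Both $S^\circ$ and $\overline{S}$ are domains.

\begin{corollary} \label{cor:val}
Let $K$ be a saturated submodule of a finitely generated free $S^\circ$-module. The quotient becomes free after shifting and inverting an element that is not nilpotent modulo $\fm$. In particular, $K$ has a splitting with $b \not\subset \fm$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:min} to the quotient, with $\fp=\fm$. If the kernel were non-zero, we could divide one of its elements by a power of $\varpi$ to obtain an element with coefficients in $S^\circ$, not all in $\fm$. This would again lie in the kernel, by saturation, which is impossible since $h$ is a non-zerodivisor modulo $\fm$.
\end{proof}

\section{The inductive statement} \label{s:ind}

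\subsection{Fibers}

Let $R$ be a domain, let $P$ be a finite length functor with a fixed decomposition into irreducibles, and put $A=\Sym(P)$. The decomposition gives $R \otimes A$ a multigrading, with $R$ in multidegree zero. For $R \otimes A$-modules, ``torsion'' and ``generically'' refer to $R$ unless we say otherwise.

Suppose $R$ is finitely generated. A {\bf family} of points $p_i$ is indexed by a set with an ultrafilter, and ``most $i$'' refers to this ultrafilter. The rows that vanish at most $p_i$ span a prime ideal. By Lemma~\ref{lem:nil}(d), most $p_i$ vanish on the whole ideal. (The same holds for points with values in an extension field.) The family is {\bf generic} if this ideal is zero.

The {\bf fiber} of $F=E \otimes R \otimes A$ at a point $p$ on $U$ is $F(p)=E(U) \otimes A(U)$. Fix a generic family. Send a finitely generated free module $F$ to the ultraproduct of the $F(p_i)$, extend this to all free modules by direct sums, and let $\Theta_a$ be the left derived functors. For a non-zero row $b \colon W \to R$, the map $\Theta_a(W \otimes M) \to \Theta_a(M)$ is surjective, since we can choose $w_i$ with $p_i(b(w_i))=1$. So $\Theta_a$ vanishes on torsion modules, and can be computed with generically exact resolutions.

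\subsection{Good algebras}

We say that a quotient $B$ of $R \otimes A$ is {\bf good} if every finitely generated $B$-module $M$ has the following properties:
\begin{itemize}
\item[(G1)] $M$ is generically noetherian.
\item[(G2)] $M$ has a generically exact resolution by finitely generated free $R \otimes A$-modules.
\item[(G3)] If $R$ is finitely generated, then $\Theta_a(M)=0$ for all $a>0$ and all generic families.
\end{itemize}
We will use (G3) in the following form. If $F_2 \to F_1 \to F_0$ is a generically exact complex of finitely generated free modules with cokernel $M$, there is a non-zero row $b$ such that the fiber is exact at every point where $b$ does not vanish. Indeed, otherwise we could form a generic family from points with inexact fiber.

For multigraded $M$, Nakayama's lemma shows that (G2) holds if and only if each $\Tor_a^A(M,\bC)$ is generically finitely generated over $R$. Thus (G2) has the two-out-of-three property in short exact sequences of such modules. By the Koszul complex, it follows from (G1) for the modules $\bigwedge^a(P) \otimes M$. Conversely, if all quotients of $M$ satisfy (G2) then $M$ satisfies (G1).

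Fix a monomial order on multidegrees. For a row $f$, let $\ini(f)$ be its component in the largest multidegree in which it is non-zero, with $\ini(0)=0$.

\begin{lemma} \label{lem:gr}
Suppose that finitely generated multigraded modules killed by $\ini(f)$ satisfy (G1) for multigraded submodules, and satisfy (G3). Then $(R \otimes A)/(f)$ is good.
\end{lemma}

\begin{proof}
Filter $M$ using generators and the monomial order. Then $\operatorname{gr} M$ is killed by $\ini(f)$. The division algorithm works generically, since multidegrees are well-ordered. It shows that submodules $N \subset N'$ agree generically if their associated graded modules do, which gives (G1). It also lifts a resolution of $\operatorname{gr} M$ as in (G2) to a filtered resolution of $M$. A fiber of the lift is exact if its associated graded is.
\end{proof}

Suppose $P$ has degree $\le d$, and let $P_d$ be its part of degree $d$. A non-zero row $f$ has {\bf order} $\delta$ if $\ini(f) \subset R \otimes \Sym^\delta(P_d)$ for some monomial order. We will prove the following statements, in which $R$ is any domain and $P$ is any functor of degree $\le d$ such that $P_d$ has length $\le \ell$.
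\begin{itemize}
\item $\rH(d,\ell)$: the algebra $R \otimes A$ is good.
\item $\rH(d,\ell,\delta)$: the algebra $(R \otimes A)/(f)$ is good if $f$ has order $\le \delta$.
\end{itemize}
The statement $\rH(d,\ell,0)$ holds by Lemma~\ref{lem:gr}, since a module killed by $\ini(f)$ is then torsion. For $d \ge 1$, the statement $\rH(d,0)$ says that $\rH(d-1,\ell)$ holds for all $\ell$.

\begin{proposition} \label{prop:zero}
The statement $\rH(0,\ell)$ holds for all $\ell$.
\end{proposition}

\begin{proof}
If $P=0$, this follows from Corollary~\ref{cor:split}, as multiplication by $b$ on $M$ factors through a free module. Now adjoin one variable $x$, and let $M$ be multigraded. Hilbert's argument gives (G1). Modules killed by $x$ satisfy (G3) by induction and the Koszul complex, and so do modules killed by a power of $x$. If $x$ is even, then in large $x$-degree $M$ is generically of the form $N \otimes \bC[x]$, which satisfies (G3) by induction.
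\end{proof}

\subsection{Reduction to finite order}

In this subsection $d \ge 1$, and we write $P=T \oplus P_d$.

\begin{lemma} \label{lem:monic}
Let $B$ be a quotient of $R \otimes \Sym(T)$ that is a domain containing $R$. Every non-zero multigraded ideal $I$ of $B \otimes \Sym(P_d)$ contains $\fc f$, for non-zero rows $\fc \subset B$ and $f \subset R \otimes \Sym(P_d)$.
\end{lemma}

\begin{proof}
We can assume $R$ is finitely generated. Put $V=\bC^{N|N}$ with $N$ large. We first claim that the points of $\Sym(P_d)$ on $V$ that annihilate a non-zero row $\phi \subset \Sym^\delta(P_d)$ have codimension at least $cN^d$, where $c>0$ depends only on $P_d$ and $\delta$. Let $\phi_j$ be the row of $j$th derivatives of $\phi$. A zero of $\phi$ kills $\phi_j$ but not $\phi_{j+1}$, for some $j<\delta$. It is then non-zero on $\phi_{j+1}(U)$ for a coordinate subspace $U$ of dimension $\le \delta d$. By Lemma~\ref{lem:pol}, the differential of $\phi_j$ at this point projects onto a non-zero subfunctor of $P_d$, evaluated on the complement of $U$. It therefore has rank at least $cN^d$ on even variables, which proves the claim.

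Choose a non-zero row $g \subset I$, homogeneous of degree $\delta$ in $P_d$, and a non-nilpotent $h \in \co(g)(U) \subset B(U)$. Fix a point of $B$ on $U \oplus V$ at which $h \ne 0$. By Lemma~\ref{lem:pol}, the ideal $I$ imposes equations on the variables $P_d(V)$ whose leading terms form a non-zero row $\phi$. These cut out a locus of codimension at least $cN^d$. The variables $T(U \oplus V)$ contribute only $O(N^{d-1})$ parameters. Hence the points of $I$ with $h \ne 0$ do not dominate the spectrum of $(R \otimes \Sym P_d)(U \oplus V)$. Choose a non-nilpotent $f_0$ vanishing on their image. Then $hf_0$ is nilpotent modulo $I$, and we apply Lemma~\ref{lem:nil}(b).
\end{proof}

\begin{proposition} \label{prop:infty}
If $\rH(d,0)$ holds, and $\rH(d,\ell,\delta)$ holds for all $\delta$, then $\rH(d,\ell)$ holds.
\end{proposition}

\begin{proof}
In this proof, ideals and modules are multigraded. Call a finitely generated module \emph{fine} if it satisfies (G2) and (G3). It suffices to show that all are fine. If not, choose a saturated ideal $\fa \subset R \otimes \Sym(T)$ that is maximal among those killing a module that is not fine. This is possible by $\rH(d,0)$. Since extensions of fine modules are fine, $\fa$ is prime. Let $B$ be the quotient by $\fa$, and put $C=B \otimes \Sym(P_d)$.

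A finitely generated $C$-module $M$ killed by a non-zero ideal is fine. Indeed, take $\fc$ and $f$ as in Lemma~\ref{lem:monic}, and replace them by their initial parts. Then $fM$ is fine by maximality of $\fa$, and $M/fM$ is fine since $f$ has finite order.

We now show that a $C$-module $M=F/K$ generated by a finite length functor of degree $\le e$ is fine, by induction on $e$. First suppose $M$ is torsion-free over $C$. For a splitting of $K$ with $b \ne 0$, the adjoint of $b-\sigma$ embeds $M$ in $D_WF$. This module has the form $\widetilde{N} \otimes \Sym(P_d)$ for a $B$-module $\widetilde{N}$. Let $N \subset \widetilde{N}$ be generated by the coefficients of the generators of $M$. Then $M \subset N \otimes \Sym(P_d)$, and the latter is fine by $\rH(d,0)$. The coefficients of degree $e$ are constant terms of generators of $M$, so the cokernel is generated in degrees $<e$. Thus $M$ is fine.

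In general, let $M_0$ be the torsion submodule of $M$ over $C$. Then $M/M_0$ is fine, so $M_0$ is generically finitely generated. It is therefore fine by the second paragraph, and so is $M$. This contradicts the choice of $\fa$.
\end{proof}

\subsection{The inductive step} \label{ss:step}

From here through \S\ref{ss:finish} we fix $d,\ell,\delta \ge 1$ and assume $\rH(d,\ell-1)$ and $\rH(d,\ell,\delta-1)$. Our goal is $\rH(d,\ell,\delta)$. Let $R_0$ be the degree zero part of the functor $R$.

\begin{lemma} \label{lem:normal}
It suffices to prove (G1) and (G3) for multigraded modules killed by a non-zero row
\[
f \subset R_0 \otimes \Sym^{\delta_1}(Q_1) \otimes \cdots \otimes \Sym^{\delta_n}(Q_n),
\]
where the $Q_j$ are among the chosen summands of $P_d$, and the $\delta_j$ are positive with sum $\delta$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:gr}, we can assume $f$ is multihomogeneous and lies in $R \otimes \Sym^\delta(P_d)$. By Lemma~\ref{lem:pol}, the degree $\delta d$ part of $\Sh_U f$ has a component in $R(U) \otimes \Sym^\delta(P_d(V))$ whose coefficients span $\co(f)(U)$. For an order that first compares degrees in $P_d(V)$, this component is the initial part. So after any generic base change $\Sh_U R \to R'$ that does not kill $\co(f)(U)$, Lemma~\ref{lem:gr} brings us to the stated form.

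Properties (G1) and (G2) descend along generic base change. For these we take $U$ large, and let $R'$ be the quotient by nilpotent rows. For (G3), start with a generic family. After enlarging the spaces and permuting their bases, most $p_i$ are defined on spaces $U \oplus U_i$ and do not kill $\co(f)(U)$, for a fixed $U$. They then form a generic family for a quotient $R'$ of $\Sh_U R$. This base change is generic and does not change fibers.
\end{proof}

Fix $f$ as in the lemma, and put $Q=Q_1 \oplus \cdots \oplus Q_n$. Let $U=\bC^{d|d}$ and let $x_0 \in Q_j(U)$ be non-zero and even. Evaluating $D_{Q_j}f$ at $x_0$ gives a row in $\Sh_U f$ of degree $(\delta-1)d$. It has the form
\begin{equation} \label{eq:local}
x_0 \phi+\rho.
\end{equation}
Here $\phi$ is the derivative of $f$ with respect to $Q_j$, a row in $R_0 \otimes \Sym^{\delta-1}(Q(V))$ with $\co(\phi)=\co(f)$. Each term of $\rho$ is of one of two kinds. It either has at most $\delta-2$ variables from $Q(V)$, or it has one variable from $Q_{j'}(U)$, with $j' \ne j$, and the rest from $Q(V)$.

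Give $Q_j(V)$ weight $\omega \gg 0$, give the other $Q_{j'}(V)$ weight $\omega+3$, and give weight~1 to all other variables and to a new variable $z$. Then $\phi$ is heavier than every term of $z\rho$. So $\phi+z\rho$ has order $\delta-1$. Note that shifting $P$ and adjoining variables of degree zero do not change $P_d$.

\section{Flattening} \label{s:flat}

In this section $R$ is finitely generated, and $M$ is a module killed by $f$. We assume $M$ is the cokernel of a multihomogeneous matrix $g \colon E_0 \otimes R \otimes A \to E \otimes R \otimes A$ between finitely generated free modules. Put $S=R \otimes A[r]$, where $r$ is a variable of degree zero. In $S \otimes A$, write $x$ and $y$ for the variables in the two copies of $A$. Let $\alpha$ be the automorphism $x \mapsto x+ry$ of $S \otimes A$. The matrix $\alpha(g)$ is the family of all translates and dilates of $g$.

\subsection{Limits along arcs}

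Put $\cO=\bC[\![\varpi]\!]$ and $\bK=\bC(\!(\varpi)\!)$. An {\bf arc} is a homomorphism $\gamma \colon S(U) \to \bK$. It is {\bf far} if it kills neither $r$ nor $\co(f)$, and $\ord \gamma(r)>\ord \gamma(Q)$; the order of a row means the least order of its elements. Let $L_D(\gamma)$ be the set of vectors with coefficients in $\cO$ that are images, under $\gamma(\alpha(g))$, of vectors over $\bK$ of degree $\le D$ in $y$. Let $Z_{D,D'}(\gamma)$ be the $\cO$-module of syzygies of $L_D(\gamma)$ of degree $\le D'$. We obtain a complex
\begin{equation} \label{eq:arc}
Z_{D,D'}(\gamma) \otimes A(U) \to L_D(\gamma) \otimes A(U) \to \cO \otimes E(U) \otimes A(U).
\end{equation}
It is a summand of the corresponding complex on any larger space.

\begin{proposition} \label{prop:arc}
There is a constant $c$ such that \eqref{eq:arc} is exact modulo $\varpi$ for every far arc, every $D \ge c$, and $D'=cD$.
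\end{proposition}

\begin{proof}
Suppose the statement fails for $c=i$ and an arc $\gamma_i$, for each $i$. Choose a non-principal ultrafilter. After enlarging spaces and permuting bases, we can assume that $\gamma_i$ is defined on $U \oplus U_i$ with $U=\bC^{d|d}$, and that $\ord \gamma_i(Q)=\ord \gamma_i(x_0)$ for a fixed $x_0 \in Q_j(U)$. Let $\Sigma$ be the quotient of $(\Sh_U S)[1/x_0]$ by the rows that vanish on most $\gamma_i$. Orders along the $\gamma_i$ define a valuation $v$ on $\Sigma$, with values in an ultrapower of $\bZ$. The element $\eta=r/x_0$ has positive valuation.

Let $y_0$ be the variable corresponding to $x_0$, and put $e=1+\eta y_0$, so that $\alpha(x_0)=x_0e$. In the free module on $\Sh_U E$ over $\Sigma^\circ \otimes (\Sh_U A)[z]$, take the saturation of the submodule generated by $\alpha(g)$ (with denominators cleared) and the multiples of $ze-1$. Homogenize it with a variable $u$ of weight~1, using the weights of \S\ref{ss:step}. Call the result $J$, and let $\overline{J}$ be its image modulo $\fm$.

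\emph{Step 1: the quotient by $\overline{J}$ is killed by a row of order $\delta-1$.}
Let $f'$ be the homogenization of $\alpha(\phi)+zx_0^{-1}\alpha(\rho)$. Let $N$ be the free $\Sigma^\circ$-module on the multidegrees that occur in $f'$, and let $K \subset N$ be the saturated submodule determined by $f'$. By \eqref{eq:local}, $K$ kills the quotient by $J$. It is enough to show that $K$ has a non-zero component modulo $\fm$ in the multidegree of $\phi(y)$, as this multidegree is the heaviest once $u$ is given weight zero.

Take a splitting $(b,\sigma)$ of $K$ with $b \not\subset \fm$, and choose $w \in W(U')$ with $b(w)$ not nilpotent modulo $\fm$. Evaluate $f'$ on a space $V$ complementary to $U'$. In the identity $b(w)f'=\sigma(w \otimes f')$, apply the retraction $\Sigma(U' \oplus V) \to \Sigma(U')$ to all coefficients. This replaces $f'$ by $r^{\delta-1}(\phi(y)+z\rho')$, where the coefficients of $\rho'$ lie in $\co(f)(Q(U)/x_0+\bC\eta)$. After division by $\varpi^{v(r^{\delta-1}\co(f))}$, this has coefficients in $\Sigma^\circ$, and its component $\phi(y)$ is non-zero modulo $\fm$. So $\sigma$ has a non-zero component in that multidegree modulo $\fm$, as required.

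\emph{Step 2: a presentation.}
By $\rH(d,\ell,\delta-1)$ over $\overline{\Sigma}$, there is a homogeneous matrix $d_1$ with finitely many columns in $J$ whose reduction $\overline{d}_1$ generically generates $\overline{J}$. We include among its columns the homogenizations of $\alpha(g)$ and $ze-1$, and a lift of the row from Step~1, the last two being multiplied by the generators. By (G2), the kernel of $\overline{d}_1$ is generically finitely generated.

Fix a weight. After shifting and inverting an element that is not nilpotent modulo $\fm$, this weight space of $J$ is a summand of the free module, by Corollary~\ref{cor:val}. The map $d_1$ is surjective onto it, after a further shift and localization, by Proposition~\ref{prop:min} applied to the cokernel. Hence the kernel of $\overline{d}_1$ is generically the reduction of the kernel of $d_1$. We can thus choose a homogeneous matrix $d_2$ with finitely many columns such that $d_1d_2=0$ and the reduced complex is generically exact.

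\emph{Step 3: specialization.}
These matrices are defined over a finitely generated subalgebra of $\Sigma^\circ$, which we take to be graded by the value group. By (G3), it has a row $b \not\subset \fm$ such that the reduced complex is exact at each point where $b \ne 0$. For most $i$, the arc $\gamma_i$ extends to an $\cO$-valued point of this subalgebra: represent the finitely generated group of exponents by sequences of integers, and send $\varpi^{(n_i)}$ to $\varpi^{n_i}$. We can twist this extension by a character of that group so that $b$ does not vanish modulo $\varpi$.

For most $i$ we thus obtain a graded complex over $\cO[y,z,u]$ that is exact modulo $\varpi$. It is therefore exact, with $\cO$-flat cokernel. Put $u=1$ and $z=1/e$. We obtain a presentation of an $\cO$-flat module over $\Lambda=\cO[y,1/e]$, whose generic fiber is the cokernel of $\gamma_i(\alpha(g))$ with $e$ inverted.

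In what follows, bounds are independent of $i$. After multiplication by a bounded power of $e$, the columns of $d_1$ lie in $L_D(\gamma_i)$ for all large $D$. Conversely, an element of $L_D(\gamma_i)$ has a homogenization of weight $O(D)$ in the $\bK$-span of the image of $d_1$. By flatness it lies in the image itself. These expressions, together with $d_2$, generate the syzygies of $L_D(\gamma_i)$ over $\Lambda$, and they have degree $O(D)$ once powers of $e$ are cleared. So, for a suitable $c$, the complex \eqref{eq:arc} becomes exact over $\Lambda$, with $\cO$-flat cokernel. Since $e \equiv 1$ modulo $\varpi$, this contradicts the choice of $\gamma_i$.
\end{proof}

\subsection{Blow-ups}

Let $\bG(U)$ be the connected group of automorphisms of $S(U)$ generated by the translations $x \mapsto x+rv$, with $v$ a point of $A$ on $U$, and by the torus that scales $r$ and the summands of $P$. A non-zero row $\cT \subset S$ is {\bf stable} if it is graded for this torus and $\alpha(\cT) \subset \cT \otimes A$. Products of stable rows are stable, and each non-zero row lies in a smallest stable row, its {\bf hull}. By Lemma~\ref{lem:pol}, the order of the hull of $W$ along an arc is the least order of $W$ along its $\bG$-translates, on all larger spaces.

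For stable $\cT$, let $\cW(\cT) \subset S[t]$ be the domain generated by $t\cT$. Its {\bf vertex} is the point at which $t\cT$ vanishes. Every point of $\cW(\cT)$ is the center of an arc of $S[t]$, and after enlarging the space we can require that a given non-zero row not vanish on the arc. This follows from curve selection and Lemma~\ref{lem:nil}(c).

\begin{lemma} \label{lem:blowup}
Let $Y$ be a finite length functor with an action of $\bG$, compatible with shifts, and let $K \subset Y \otimes S$ be a saturated invariant submodule. Put $K(\cT)=K[t] \cap (Y \otimes \cW(\cT))$. Every stable row has a multiple $\cT$ by a stable row such that, at each point of $\cW(\cT)$ other than the vertex, $K(\cT)$ has a splitting whose row does not vanish there.
\end{lemma}

\begin{proof}
Suppose each multiple $\cT$ has a bad point, and choose an arc $\gamma_\cT$ centered there. The description of splittings by pairs $(h,\pi)$ shows that $\bG$-translates of bad points are bad. Let $v_\cT(W)$ be the order of the hull of $W$ along $\gamma_\cT$. This is additive on products, since $\bG$ is connected, and it is finite if $\cT$ is a multiple of the hull of $W$. Choose an ultrafilter on the set of $\cT$'s that contains the set of multiples of each stable row. The $v_\cT$ then define a valuation $v$ on $S$.

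Apply Corollary~\ref{cor:val} to $K[\Gamma] \cap (Y \otimes S^\circ)$, and take a homogeneous component of the splitting. We obtain a splitting $(b,\sigma)$ of $K$ with $v(\co(\sigma)) \ge v(b)$. Let $\cT_1$ be the hull of $b+\co(\sigma)$. For most $\cT$ we have $\cT=\cT_1\cT_2$ and $v_\cT(b)=v_\cT(\cT_1)$. Multiplying $(b,\sigma)$ by $t\cT_2$ gives a splitting of $K(\cT)$. Its row does not vanish at the center of some translate of $\gamma_\cT$, which is a contradiction.
\end{proof}

\begin{proposition} \label{prop:flat}
There is a stable row $\cT=\cT'(Q+\bC r)$, with $\cT'$ stable, and a matrix $G \colon E_1 \otimes \cW \to E \otimes \cW$ over $\cW=\cW(\cT)$, with $E_1$ of finite length, such that:
\begin{enumerate}
\item[(a)] $G$ is homogeneous for the torus, and homogeneous of some degree $k$ in $t$. On putting $r=t=1$, its image agrees generically with that of $g$.
\item[(b)] Let $\ff$ be the ideal generated by $tr\cT'$, and let $\fq$ be a prime containing $\ff$ but not $t\cT$. Then $\Tor_1^{\cW}(\coker \alpha(G), \cW/\fq)$ is a torsion $\cW/\fq$-module.
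\end{enumerate}
\end{proposition}

Here $\alpha(G)$ is a matrix over $\cW \otimes A$, of which $\alpha$ is an automorphism.

\begin{proof}
Take $D=c$ and $D'=c^2$, with $c$ as in Proposition~\ref{prop:arc}. Let $L$ be the saturation of the $S$-module $\alpha(g)(E_0 \otimes S \otimes A_{\le D})$, and let $Z$ be the kernel of $L \otimes A_{\le D'} \to E \otimes S \otimes A$. Both are saturated submodules of finitely generated free $S$-modules. They are invariant if translations act by $(x,y) \mapsto (x+rv,y-v)$, and the torus acts so that $x+ry$ is homogeneous. Apply Lemma~\ref{lem:blowup} to $L \oplus Z$, starting with the product of $Q+\bC r$ and the hull of $\co(g)$. We obtain $\cT$ and a complex
\[
Z(\cT) \otimes A \to L(\cT) \otimes A \to E \otimes \cW \otimes A.
\]
Let $N$ be its cokernel. On each space, its terms are flat over $\cW$ away from the vertex.

Let $w$ be a point other than the vertex at which $\ff$ vanishes. A sufficiently general arc centered at $w$ is far. Since $L(\cT)$ and $Z(\cT)$ are summands near $w$, the complex pulls back to \eqref{eq:arc} along such an arc. Its fiber at $w$ is therefore exact. By the local criterion for flatness, $N(U)$ is flat over $\cW(U)$ at all points above $w$. So $\Tor_1^\cW(N,\cW/\fq)(U)$ is supported over the vertex for every $U$, and this $\Tor$ is torsion by Lemma~\ref{lem:nil}(b).

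Finally, $\alpha^{-1}(L(\cT) \cdot A)$ is a submodule of $E \otimes \cW \otimes A$ that is invariant under translation in $y$ alone. It is therefore $L_0 \otimes A$, for a graded submodule $L_0 \subset E \otimes \cW$. By Lemma~\ref{lem:nil}(d), finitely many splittings suffice to cover the complement of the vertex. So for large $k$, the part $E_1$ of $L_0$ of degree $k$ in $t$ generates $L_0$ away from the vertex. Let $G$ be the inclusion of $E_1$. Then $\coker \alpha(G)$ agrees with $N$ away from the vertex, which gives (b).

By Lemma~\ref{lem:nil}(c), the columns of $G$ vanish in the quotient of $M$ by its torsion. Conversely, $E_1$ contains the product of $t^kg$ with a stable row. On putting $r=1$, a stable row contains a non-zero row of $R$, namely the row of its highest derivatives. This gives (a).
\end{proof}

\section{Wick modules} \label{s:wick}

We keep the algebra $\cW$ of Proposition~\ref{prop:flat}, and now write $\cT$ for its generating row $t\cT$. Let $\partial \colon \cW \to P \otimes \cW$ be the part of $\alpha$ linear in $y$. We have $\cT=\bigoplus \cT_j$, graded by degree in $r$, and $\partial$ raises this degree by one.

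\subsection{Definitions}

Equip finite length functors with inner products on their multiplicity spaces, in such a way that evaluation on a Hilbert superspace respects adjoints and tensor products. We take the gradings of $\cT$ to be orthogonal.

A {\bf unitary species} $\cS$ is a linear, adjoint-preserving functor from finite length functors to inner product spaces. The example to keep in mind is $\cS(X)=X(U) \otimes H$, with $U$ a Hilbert superspace. An {\bf operator} $W \to W'$ on $\cS$ is a family of maps $\cS(X \otimes W) \to \cS(X \otimes W')$, natural in $X$ and having adjoints. It can be applied to any factor $W$ in a tensor product. Two operators {\bf commute} if they do so when applied to different factors. Maps of functors give operators, which we call {\bf constants}; their norms do not depend on $\cS$ or $X$.

An action of $\cW$ on $\cS$ assigns an operator $W \to \one$ to each row $W \to \cW$, linearly and multiplicatively. Matrices over $\cW$ are composites of constants and rows, and so they act too. For rows $a \colon W \to \one$ and $b \colon W' \to \one$, let $\no{b^*a}$ be the operator $W \to W'$ that first creates a new factor $W'$ by $b^*$, and then applies $a$ to the old factor. Extend this notation to matrices, leaving constants in place. A {\bf Wick module} is a unitary species with an action of $\cW$ such that, for all rows $a$ and $b$,
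\begin{equation} \label{eq:wick}
b^*a=\sum_{n \ge 0} \frac{1}{n!}\, \no{(\partial^nb)^*(\partial^na)}.
\end{equation}
No traces occur in this formula. This is why the estimates below are independent of the number of variables.

Let $\cH$ be a species of Hilbert spaces on which the rows of $\cW$ act by bounded operators that commute with each other's adjoints. Put $\cF(X)=\bigoplus_n \cH(X \otimes \Sym^n P)$, with the Fock inner product. Multiplication gives an operator $x \colon P \to \one$, with $x^*x=1+\no{x^*x}$, and $\cN=xx^*$ acts by $n$ on the $n$th summand. Let $\cW$ act on $\cF$ through $\alpha$. As $x^*$ acts by differentiation, the Leibniz rule gives \eqref{eq:wick}. A {\bf Fock module} is a graded orthogonal summand of a Wick module of this form.

\subsection{Estimates}

Let $a$ be the row $\cT$, with components $a_j$, and put $m=aa^*$ and $\|\psi\|_k^2=\langle m^k\psi,\psi \rangle$. A {\bf word} of length $k$ is a composite of constants and $k$ {\bf letters} $a$ or $a^*$. The constants $C$ below depend on the words involved, but not on the module. Everything in \S\S 5.2--5.3 applies equally to the algebra generated by any $\partial$-stable row of $\cW$, decomposed so that $\partial$ raises the index.

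\begin{lemma} \label{lem:sob}
In a Wick module, $\|\psi\|_k$ and $\|a^{*k}\psi\|$ are comparable, and $\|w\psi\| \le C\|\psi\|_k$ for each word $w$ of length $k$.
\end{lemma}

\begin{proof}
By \eqref{eq:wick}, a word with $k$ letters of each kind can be put in the \emph{normal form} $a^k c\, a^{*k}$, with $c$ constant. Applying this to $w^*w$ and $m^k$ bounds $\|w\psi\|$ and $\|\psi\|_k$ by $C\|a^{*k}\psi\|$.

We prove the reverse inequality by induction on $k$. If it fails, there is a sequence of vectors with $\|a^{*k}\psi\|=1$ and $\|\psi\|_k \to 0$. Passing to a subsequence, let $j$ be the largest index such that $\|a^{*(k-1)}a_j^*\psi\|$ stays away from zero, while the same quantity tends to zero for larger indices. Since $\partial$ raises indices, the normal form shows that $\langle w\psi,\psi \rangle \to 0$ whenever $w$ has $k$ letters of each kind, one of index $>j$. We can thus commute $a_j$ and $a_j^*$ past other letters with error $o(1)$. Put $m_j=a_ja_j^*$ and $l=\lfloor k/2 \rfloor$. The inductive hypothesis, applied to $a_j^*\psi$, gives
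\[
\|a^{*(k-1)}a_j^*\psi\|^2 \le C\langle m^l m_j m^{k-1-l}\psi,\psi \rangle+o(1).
\]
If $k$ is odd, the inner product is at most $\|\psi\|_k^2$, as $m_j \le m$. If $k$ is even, it is at most $C\|\psi\|_k$ by Cauchy--Schwarz. Either way it tends to zero, a contradiction.
\end{proof}

For $\chi \colon \bN \to \mathbf{R}$, put $[\chi]=\sup (n+1)^{l/2}|\Delta^l\chi(n)|$. Here $\Delta$ is the forward difference, and the supremum is over all $n$ and $1 \le l \le l_0$, with $l_0$ depending only on the words involved. We also write $\chi$ for $\chi(\cN)$.

\begin{lemma} \label{lem:comm}
In a Fock module, the following hold.
\begin{enumerate}
\item[(a)] For a word $w$ of length $k_1+k_2$, we have $|\langle [w,\chi]\psi,\psi' \rangle| \le C[\chi]\,\|\psi\|_{k_1}\|\psi'\|_{k_2}$.
\item[(b)] We have $\|\chi\psi\|_k \le C(\sup|\chi|+[\chi])\|\psi\|_k$.
\item[(c)] Every power of $m$ is essentially self-adjoint.
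\end{enumerate}
\end{lemma}

\begin{proof}
We can work in $\cF$. Newton's interpolation formula gives
\begin{equation} \label{eq:newton}
\chi a=\sum_{n \ge 0} \frac{1}{n!}\, x^n (\partial^n a)(\Delta^n\chi),
\end{equation}
and we also have $x^*a=\no{x^*a}+\partial a$. Call an operator \emph{small} if it is a sum of composites of constants with one operator $x^i(\Delta^l\chi)x^{*j}$, where $l \ge \max(1,i+j)$. It has norm at most $C[\chi]$. By the two formulas, $[w,\chi]$ is a sum of words with one small operator inserted. They also allow us to move $a$ to the left past a small operator, and $a^*$ to the right, keeping it small. So if $w'$ is a word of length $k$ with a small operator inserted, then $w'^*w'=a^kBa^{*k}$ with $\|B\| \le C[\chi]^2$. Splitting the words after $k_1$ letters gives (a), and (b) follows on taking $w=a^{*k}$.

For (c), suppose $\psi$ lies in the Hilbert completion and $(m^k+1)\psi=0$ in each degree. Put $\chi=(\cN+K)^{-q}$, with $q$ so large that the pairings below converge. Apply \eqref{eq:newton} to $\chi$ and $\chi^{-1}$ in the normal form of $m^k$. We find $\chi m^k\chi^{-1}-m^k=a^kBa^{*k}$, with $\|B\|=O(K^{-1/2})$. For $K$ large, pairing the equation $(\chi m^k\chi^{-1}+1)\chi\psi=0$ with $\chi\psi$ gives $\psi=0$.
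\end{proof}

\subsection{Limits}

A Wick module $\cS$ is {\bf regular} if the closure of $m$ is self-adjoint and injective, and $\cS$ is the intersection of the domains of all its positive and negative powers. We topologize $\cS$ by the norms $\|\psi\|_q=\|m^{q/2}\psi\|$. By Lemma~\ref{lem:sob}, duality and interpolation, a word of length $l$ satisfies $\|w\psi\|_q \le C\|\psi\|_{q+l}$ for all real $q$. A Fock module on which $m$ is bounded below by a positive constant has a regular completion, by Lemma~\ref{lem:comm}(c).

Fix a non-principal ultrafilter on $\bN$. The {\bf limit} of a sequence of regular modules $\cS_i$ consists of the sequences $(\psi_i)$ that are bounded in every norm $\|\cdot\|_q$, modulo those whose norm tends to zero. The uniform estimates show that $\cW$ acts on it and satisfies \eqref{eq:wick}. Compactly supported continuous functions of $m$ act termwise. Decomposing vectors according to dyadic intervals in the spectrum of $m$ shows that the limit is regular. A {\bf limit module} is an orthogonal summand of a limit of completed Fock modules.

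A row is {\bf central} on $\cS$ if all its derivatives act by zero. By \eqref{eq:wick}, it then commutes with all letters.

\begin{lemma} \label{lem:central}
Let $\cS$ be regular.
\begin{enumerate}
\item[(a)] If $b$ is central then $bb^*$ is essentially self-adjoint, and its spectral projections cut out summands of $\cS$.
\item[(b)] If $b$ is a $\partial$-stable row then $\cS$ is the sum of a summand on which $b$ acts by zero and one in which the image of $b$ is dense.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The operator $\beta=bb^*$ is continuous on $\cS$ and commutes with $m$, hence with its resolvents. For large $q$, the operator $\beta(m^q+m^{-q})^{-1}$ is bounded and symmetric. So $\beta$ has a self-adjoint closure that commutes strongly with $m$. Its resolvents preserve $\cS$, and therefore commute with the letters, and the same follows for its spectral projections.

(b) Apply (a) to the highest derivatives of $b$, which are central. Pass to the summand on which they vanish, and repeat.
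\end{proof}

We regard a continuous functional on $\cS(X)$ as a generalized vector. Words act on these by duality.

\begin{lemma} \label{lem:loc}
Let $\cS_i$ be regular and let $\xi_i \in \cS_i(X)$, with $\|\xi_i\|_k$ bounded above and away from zero. Suppose $\|w\xi_i\|_{k-l} \to 0$ for each $w$ in a countable set of words, where $l$ is the length of $w$. Then there are $\lambda_i>0$ such that, after $a$ is replaced by $\lambda_i^{-1/2}a$ on $\cS_i$, suitable multiples of the $\xi_i$ define a non-zero generalized vector $\xi$ of the limit, with $w\xi=0$ for all these words.
\end{lemma}

\begin{proof}
Omit the index $i$. Let $\Pi_n$ be the spectral projection of $m$ for $[2^n,2^{n+1})$, and put $\mu_n=\|\Pi_n\xi\|_k^2$. Let $e_n$ be the sum of $\|\Pi_nw\xi\|^2_{k-l}$ over a finite set of the words. If this set grows slowly enough with $i$, then $\sum e_n \le \theta$ with $\theta \to 0$. Summing over $n$ shows that some $n$ with $\mu_n>0$ satisfies
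\[
\sum_{n'} 2^{-|n-n'|}(\mu_{n'}+e_{n'}/\theta) \le C\mu_n.
\]
Take $\lambda=2^n$, and scale $\xi$ so that $\Pi_n\xi$ is a unit vector. The inequality shows that $\xi$ is bounded, and $w\xi$ tends to zero, in the dual of $\|\cdot\|_q+\|\cdot\|_{-q}$, for a $q$ depending only on $k$ and $w$. The limit pairs non-trivially with $\Pi_n\xi$.
\end{proof}

\subsection{The structure of limit modules}

The following is a version of the Stone--von Neumann theorem. For a $\partial$-stable ideal $\fp$, let $R_\fp$ be the kernel of $\partial$ in $\cW/\fp$.

\begin{proposition} \label{prop:svn}
Suppose $R_\fp$ is a domain. There are non-zero rows $b \subset \fb$ in $R_\fp$ and a row $g$ in $\cW/\fp$ with the following property. Let $\cS$ be a limit module killed by $\fp$, on which $\fb$ is bounded, and on which $bb^*$ and $m$ are bounded below by positive constants. Then $\cS$ is the completion of a Fock module. Moreover $\cN=zz^*$, where $z$ is the composite of $g$ with a bounded operator that commutes with all letters.

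Given a retraction of algebras $\ev \colon \cW/\fp \to R_\fp$, we can arrange that $\cW$ acts on the species $\cH$ of this Fock module through $\ev$.
\end{proposition}

\begin{proof}
\emph{Step 1: linear coordinates.}
Call a row \emph{linear} if its derivative has coefficients in $R_\fp$. The derivatives of linear rows form a submodule $K \subset P \otimes R_\fp$. Choose a splitting $b \colon W \to R_\fp$, $\sigma \colon W \otimes P \to K$ with $b \ne 0$, and a linear row $g$ with $\partial g=\sigma$. If $\ev$ is given, subtract $\ev(g)$ from $g$.

Let $h$ be any row of $\cW/\fp$, and let $\partial^nh$ be its last non-zero derivative. This is a symmetric tensor, each slot of which lies in $K$. So $b^nh-g^n(\partial^nh)/n!$ has vanishing $n$th derivative. By induction, $b^Na$ is a polynomial in $g$ with coefficients in $R_\fp$, for some $N$. The row $g_0=b \otimes g-g(1 \otimes \sigma)$ also lies in $R_\fp$. Let $\fb$ contain $b$, $g_0$, $\co(\sigma)$ and these coefficients.

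On $\cS$, put $\beta=bb^*$. The operator $\pi'=\sigma b^*\beta^{-1} \colon P \to P$ satisfies $\pi'\sigma=\sigma$, and so is idempotent. Let $\pi$ be the orthogonal projection onto its image, which lies in the $C^*$-algebra generated by $\pi'$. Put $z=gb^*\beta^{-1}\pi$. Then \eqref{eq:wick} gives
\begin{equation} \label{eq:ccr}
z^*z=\pi+\no{z^*z}, \qquad g=z\sigma+g_0b^*\beta^{-1}.
\end{equation}
Thus $a$ is a polynomial in $z$, with bounded coefficients that commute with all letters, and $\partial a$ is its formal derivative. Put $\cN=zz^*$.

\emph{Step 2: integrability.}
Let $a'$ be a $\partial$-stable row of $\cW$ containing $1$ and lifts of $g$ and $\fb$, and put $m'=a'a'^*$. We choose $a'$ so that its image in $\cW/\fp$ is spanned by $1$, $g$ and $\fb$. Form the limit of the Fock modules that define $\cS$ a second time, using $m'$ in place of $m$. This limit contains $\cS$. By Lemma~\ref{lem:central}, it has a summand $\cS' \supset \cS$, over the algebra generated by $a'$, on which the same bounds on $\fb$ and $\beta$ hold, as do the finitely many relations used to define $z$ and prove \eqref{eq:ccr}. We also impose $a' \cap \fp=0$ on $\cS'$.

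On $\cS'$, we have $m'=zhz^*+(\text{terms of degree} \le 1 \text{ in } z,z^*)$, where $h$ is bounded and at least a positive multiple of $\pi$. The same is true, uniformly, of $m_s=(1-s)m'+s(\cN+1)$ for $0 \le s \le 1$. The normal form of $m_s^{2n}$ therefore shows that $\|m_s^n\psi\|+\|\psi\|$ is comparable to $\|(\cN+1)^n\psi\|$, uniformly in $s$. Apply the Kato--Rellich theorem finitely many times along this path. We find that every power of $\cN$ is essentially self-adjoint on $\cS'$, and that $\cS'$ is the intersection of their domains. The relation $z^*\cN=(\cN+1)z^*$ thus passes to spectral projections. Since
\[
\cN(\cN-1)\cdots(\cN-n+1)=z^nz^{*n},
\]
and $z^{*n}$ kills vectors with spectral support in $[0,n)$, the spectrum of $\cN$ lies in $\bN$.

The expression for $m$ in terms of $z$ defines a symmetric operator on $\cS'$ that extends $m$ on $\cS$. As $\cS$ is regular, the orthogonal projection onto its closure therefore maps $\cS'$ onto $\cS$. This projection commutes with $z$ and $z^*$. So the conclusions about $\cN$ hold on $\cS$.

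\emph{Step 3: conclusion.}
Let $\cH=\ker \cN$. By \eqref{eq:ccr}, $z^n$ identifies the image of $\Sym^n(\pi)$ on $\cH(X \otimes \Sym^nP)$ with the $n$-eigenspace of $\cN$ on $\cS(X)$, compatibly with the Fock inner product. Let $\cW$ act on $\cH$ by taking constant terms of polynomials in $z$. Taylor's formula identifies the sum of the eigenspaces with a summand of $\cF$. If $\ev(g)=0$, then $g_0=\ev(g_0)=0$, so $g$ has no constant term, and the constant term of $a$ is $\ev(a)$.
\end{proof}

\section{Syzygies of large degree} \label{s:syz}

Let $G$, $k$ and $\ff$ be as in Proposition~\ref{prop:flat}. Choose matrices $Z_1,Z_2,\ldots$, each with finitely many columns, that generate the syzygies of $G$ over $\cW$. We take them homogeneous for the torus, and of degrees $l_1,l_2,\ldots$ in $t$. For $Z=(Z_1,\ldots,Z_n)$ and a vector $\varphi=(\varphi_1,\ldots,\varphi_n)$ in its source, put $\|\varphi\|_+^2=\sum \|\varphi_\nu\|^2_{k+l_\nu}$. Write $\langle \psi,\psi' \rangle_k=\langle m^k\psi,\psi' \rangle$.

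\subsection{Ghosts}

A {\bf ghost} in a regular module $\cS$ is a generalized vector $\xi$ of $\cS(E_1)$ such that $G\xi=0$ and $Z_\nu^*m^k\xi=0$ for all $\nu$. Thus it is a syzygy that is orthogonal to all the algebraic ones.

\begin{theorem} \label{thm:ghost}
A limit module killed by $\ff$ has no non-zero ghosts.
\end{theorem}

The proof occupies \S\S\ref{ss:setup}--\ref{ss:inhom}.

\subsection{The set-up} \label{ss:setup}

We argue by induction on an integer $j$ such that $\cT_{j'}$ acts by zero for all $j'>j$. If $j<0$ then $m=0$, and the module is zero. Suppose there is a counterexample for $j$, but none for $j-1$. Let $\fp$ be the largest $\partial$-stable ideal that kills it. By Lemma~\ref{lem:nil}(d), we can choose the counterexample $\cS$ so that the radical of $\fp$ is maximal.

Let $b$ be a non-zero row of $R_\fp$. It is central and acts non-trivially, so $bb^*$ is not nilpotent, and $b$ is not in the radical of $\fp$. By maximality:
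\begin{equation} \label{eq:dagger}
\text{the summand $\ker(bb^*)$ of $\cS$ has no non-zero ghosts.}
\end{equation}
It follows that $R_\fp$ is a domain. It also follows, by Lemma~\ref{lem:central}(a), that for any finitely many such rows we can pass to a summand, still having a non-zero ghost, on which each $bb^*$ is bounded above and below by positive constants.

The row $a_j$ lies in $R_\fp$, and is non-zero by induction. We make $a_ja_j^*$ bounded above and below, and apply Proposition~\ref{prop:svn}. Thus $\cS$ is a completed Fock module. Its vectors are those whose components decrease rapidly with the degree, and the components of a ghost grow at most polynomially. Let $\fI \subset \cW/\fp$ be the ideal generated by the $\cT_{j'}$ with $j'<j$. There are two cases.

\subsection{The homogeneous case}

Suppose $\fI \cap R_\fp=0$. Then $\cW/\fp=R_\fp \oplus \fI$. The projection to $R_\fp$ is a retraction, which we use in Proposition~\ref{prop:svn}. Its kernel $\fq \subset \cW$ is a prime that contains $\ff$ but not $\cT$, and $\cW$ acts on $\cH$ through $\cW/\fq=R_\fp$.

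Only $\cT_j$ acts non-trivially on $\cH$, so $a_{j'}$ acts on $\cS$ as a homogeneous polynomial of degree $j-j'$. Hence $m$ commutes with $\cN$, and $G$ and the $Z_\nu$ are homogeneous for suitable gradings of their sources. Homogeneous components of ghosts are therefore ghosts. So there is a non-zero ghost $\xi$ that is an actual vector, lying in $\cH(E_1 \otimes A_{\le n})$ for some $n$.

On $E_1 \otimes A_{\le n}$, the map $\alpha(G)$ reduces to a matrix $\overline{G}$ over $R_\fp$. Choose a splitting $(b,\sigma)$ of its image with $b \ne 0$, and lift $\sigma$ to a map $\sigma'$ into its source. Then $b-\sigma'\overline{G}$ takes values in $\ker \overline{G}$. Since $b^*$ commutes with $\overline{G}$, we have
\[
bb^*\xi=(b-\sigma'\overline{G})b^*\xi.
\]
By Proposition~\ref{prop:flat}(b), some non-zero row $b'$ multiplies the image of $b-\sigma'\overline{G}$ into the $A$-module generated by finitely many of the $\alpha(Z_\nu)$. Thus $(b'b'^*)(bb^*)\xi=Z\varphi$ for some $Z$ and some $\varphi$ in $\cF$, which we can project to $\cS$. As $\xi$ is a ghost, we obtain $\langle \xi,(b'b'^*)(bb^*)\xi \rangle_k=0$. Hence $(b'b)^*\xi=0$, contradicting \eqref{eq:dagger}.

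\subsection{The inhomogeneous case} \label{ss:inhom}

Now suppose there is a non-zero row $b \subset \fI \cap R_\fp$. We can assume $bb^*$ is bounded below by a positive constant. For $0<s \le 1$, let $\cS^s$ be the Fock module obtained by multiplying the action of $\cT_{j'}$ on $\cH$ by $s^{j'}$, for every $j'$. It has the same underlying species as $\cS$, and $a_{j'}$ acts on it by $s^{j'}s^\cN a_{j'}s^{-\cN}$. A vector is {\bf polynomial} if it has finitely many non-zero components.

\begin{lemma} \label{lem:approx}
For each $\epsilon>0$ there exist $s_0>0$, $n_0$, $C_\epsilon$ and $Z=(Z_1,\ldots,Z_n)$ with the following property. Let $\psi \in \cS^s(E_1)$ be polynomial. Suppose that $s \le s_0$, or that $\psi$ has no components of degree $<n_0$. Then there is a polynomial $\varphi$ with
\[
\|\varphi\|_+ \le C_\epsilon\|\psi\|_k, \qquad \|\psi-Z\varphi\|_k \le \epsilon\|\psi\|_k+C_\epsilon\|G\psi\|.
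\]
\end{lemma}

\begin{proof}
Otherwise, let $(s_i,\psi_i)$ be a counterexample for $s_0=1/i$ and $n_0=n=i$ and $C_\epsilon=2i$, with $\|\psi_i\|_k=1$. Taking $\varphi=0$ shows that $\|G\psi_i\| \to 0$. Choose a polynomial $\varphi$ that very nearly minimizes $\|\psi_i-Z\varphi\|_k^2+i^{-2}\|\varphi\|_+^2$, and put $\xi_i=\psi_i-Z\varphi$. Then $\|\varphi\|_+ \le 2i$, and so $\epsilon \le \|\xi_i\|_k \le 2$. The variational equation gives
\[
|\langle \xi_i,Z\varphi' \rangle_k| \le 3i^{-1}\|\varphi'\|_+ \quad \text{for all $\varphi'$}, \qquad |\langle \xi_i,\psi_i \rangle_k| \ge \epsilon^2/2.
\]
If $s_i$ does not tend to zero, then $\psi_i$ lives in degrees $\ge i$. In this case, multiply $\xi_i$ by a smooth cutoff $\chi$ that is $0$ below $i/4$ and $1$ above $i/2$. Since $[\chi] \to 0$, Lemma~\ref{lem:comm} shows that the ghost equations still hold asymptotically. The pairing with $\psi_i$ is unchanged.

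By Lemma~\ref{lem:loc}, we obtain a non-zero ghost in a limit of rescalings of the $\cS^{s_i}$. Write $\widetilde{a}$ for the rescaled letters, and put $\kappa_i=s_i^j\lambda_i^{-1/2}$. Then
\[
\widetilde{a}_j=\kappa_ia_j, \qquad s_i^\cN a_{j'}s_i^{-\cN}=s_i^{j-j'}\kappa_i^{-1}\widetilde{a}_{j'}.
\]
If $\kappa_i \to 0$ then $\cT_j$ acts by zero on the limit, contrary to the inductive hypothesis. So $\kappa_i^{-1}$ is bounded.

Suppose $s_i \to 0$. The row $b$ commutes with $\cN$, and is a sum of words that each contain a letter of index $<j$. So $b$ acts by zero on the limit. This is impossible, as $bb^*$ is bounded below.

Suppose instead that $s_i$ is bounded away from zero. Then $\lambda_i$ is bounded above and below. By Proposition~\ref{prop:svn}, $s_iz=s_i^\cN zs_i^{-\cN}$ is a sum of words in the $\widetilde{a}$ with bounded coefficients that commute with all letters. So every vector of the limit has finite moments with respect to $\cN$, and its part of degree $\ge i/4$ tends to zero in every norm. It therefore pairs to zero with the ghost, which is again a contradiction.
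\end{proof}

\begin{lemma} \label{lem:rapid}
The components of a ghost $\xi$ of $\cS$ decrease rapidly.
\end{lemma}

\begin{proof}
Let $\chi_\nu$ be a smooth dyadic partition of unity on $\bN$, so that $[\chi_\nu]=O(2^{-\nu/2})$. Let $\widetilde{\chi}_\nu$ be the sum of the $\chi_\mu$ with $|\mu-\nu| \le 2$. For large $\nu$, apply Lemma~\ref{lem:approx} to $\chi_\nu\xi$, with $s=1$ and $\epsilon=1/2$. Words change degrees by a bounded amount, so the ghost equations and Lemma~\ref{lem:comm} give
\[
\|G\chi_\nu\xi\| \le C2^{-\nu/2}\|\widetilde{\chi}_\nu\xi\|_k, \qquad |\langle \chi_\nu\xi,Z\varphi \rangle_k| \le C2^{-\nu/2}\|\widetilde{\chi}_\nu\xi\|_k\|\varphi\|_+.
\]
Pairing $\chi_\nu\xi$ with $(\chi_\nu\xi-Z\varphi)+Z\varphi$, we find $\|\chi_\nu\xi\|_k \le C2^{-\nu/2}\|\widetilde{\chi}_\nu\xi\|_k$. These norms grow at most exponentially in $\nu$, and iterating the inequality gives the result.
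\end{proof}

Lemma~\ref{lem:approx} gives no control in small degrees when $s=1$. We now remove this defect by using a norm in which $s$ varies slowly with the degree.

\begin{lemma} \label{lem:dense}
A vector $\psi \in \cS(E_1)$ with $G\psi=0$ is orthogonal, for $\langle \,,\, \rangle_k$, to every ghost.
\end{lemma}

\begin{proof}
Take $\epsilon$ small, and then $L$ large. In this proof, $C$ is independent of both. Put $u(n)=(1+n/L^2)^{1/2}$. Choose a smooth $\chi$ supported in $(-1,1)$ whose integer translates sum to~1. For $\nu \ge 1$ put $\chi_\nu=\chi(u-\nu)$, and define $\widetilde{\chi}_\nu$ as in the previous proof. Then $[\chi_\nu] \le C/L$. The $\nu$th \emph{window} is the set of degrees with $|u-\nu| \le 5$. It has length at most $CL^2\nu$.

Let $s_0$, $n_0$, $C_\epsilon$, $Z$ be as in Lemma~\ref{lem:approx}. Choose a non-decreasing sequence $s_\nu$ that equals $s_0$ as long as the $\nu$th window meets $[0,n_0]$, equals $1$ for large $\nu$, and satisfies
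\[
\log(s_{\nu+1}/s_\nu) \le 1/(L^2\nu).
\]
This is possible because the harmonic series diverges. Let $D_s$ act as $s^{\cN-\kappa}$ on the part of $E_1$ on which $G$ has degree $\kappa$ in $r$. On polynomial vectors, it carries the kernel of $G$ and the image of $Z$ in $\cS$ to those in $\cS^s$. Put
\[
N_\nu(\psi)=c_\nu\|D_{s_\nu}\psi\|_k,
\]
where the norm is taken in $\cS^{s_\nu}$, and the $c_\nu>0$ satisfy $c_\nu s_\nu^{L^2\nu^2}=c_{\nu+1}s_{\nu+1}^{L^2\nu^2}$.

If $|\mu-\nu| \le 10$ and $\psi$ is supported in the $\nu$th window, then $N_\mu(\psi) \le CN_\nu(\psi)$. To see this, put $\theta=(s_\mu/s_\nu)^{\cN-L^2\nu^2}$. Near the window, $\theta$ and $\theta^{-1}$ are bounded by $C$, and $\theta^2$ agrees with a function whose supremum and seminorm $[\,\cdot\,]$ are at most $C$. Up to bounded scalars, $c_\mu D_{s_\mu}$ is $\theta c_\nu D_{s_\nu}$, and the letters $a_{j'}^*$ of $\cS^{s_\mu}$ are $\theta^{-1}a_{j'}^*\theta$ in terms of those of $\cS^{s_\nu}$. The claim now follows from Lemmas~\ref{lem:sob} and~\ref{lem:comm}(b).

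Define a norm on $\cS(E_1)$ by $N(\psi)^2=\sum_\nu N_\nu(\chi_\nu\psi)^2$, and suppose $G\psi=0$. Work in $\cS^{s_\nu}$, and put $\psi'=D_{s_\nu}\psi$. Then $\|G\chi_\nu\psi'\| \le (C/L)\|\widetilde{\chi}_\nu\psi'\|_k$. Lemma~\ref{lem:approx} applies to $\chi_\nu\psi'$ for every $\nu$, and gives a vector $\varphi_\nu$. The error
\[
\chi_\nu\psi'-Z\widetilde{\chi}_\nu\varphi_\nu=\widetilde{\chi}_\nu(\chi_\nu\psi'-Z\varphi_\nu)+[\widetilde{\chi}_\nu,Z]\varphi_\nu
\]
is supported in the $\nu$th window, and has norm at most $C(\epsilon+C_\epsilon/L)\|\widetilde{\chi}_\nu\psi'\|_k$. Transport these vectors back to $\cS$ and sum over $\nu$. The windows have bounded overlap, so the previous paragraph gives a rapidly decreasing $\varphi$ with
\[
N(\psi-Z\varphi) \le C(\epsilon+C_\epsilon/L)N(\psi) \le \tfrac{1}{2}N(\psi).
\]
Iterating, $\psi$ is a limit for $N$ of vectors in the image of $Z$. For large $\nu$, the norm $N_\nu$ is a fixed multiple of $\|\cdot\|_k$. So by Lemma~\ref{lem:rapid}, pairing with a ghost is continuous for $N$. This pairing vanishes on the image of $Z$.
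\end{proof}

By the last two lemmas, every ghost of $\cS$ is orthogonal to itself. This completes the proof of Theorem~\ref{thm:ghost}.

\subsection{Application to fibers}

We now put $r=t=1$, and regard $G$ and the $Z_\nu$ as multihomogeneous matrices over $R \otimes A$. Let $b \subset R$ be a non-zero row that then lies in $\cT$.

\begin{corollary} \label{cor:fiber}
There exist $n_0$ and $Z=(Z_1,\ldots,Z_n)$ such that, at every point $p$ of $R$ where $b$ does not vanish, $\ker G(p)$ and $\im Z(p)$ agree in all degrees $\ge n_0$ in the variables $Q$.
\end{corollary}

\begin{proof}
Let $p$ be such a point on $U$, and give $U$ an inner product. Let $\cW$ act on $\cH(X)=X(U)$ through $p$, with $x=0$ and $r=t=1$. The associated Fock module is $X(U) \otimes A(U)$, on which $G$ acts as $G(p)$. The operator $m$ preserves multidegrees, and is bounded below since $b(p) \ne 0$.

Suppose the statement is false. For each $i$ we obtain such a module and a multihomogeneous $\xi_i \in \ker G$ of degree $\ge i$ in $Q$, with $\|\xi_i\|_k=1$, that is orthogonal for $\langle \,,\, \rangle_k$ to the images of $Z_1,\ldots,Z_i$. Let $h$ be the row $tr\cT'$ that generates $\ff$. Since $r=1$, the product of $h$ with the row $x_Q$ of variables from $Q$ is a word of length one. The operator $x_Qx_Q^*$ is the degree in $Q$. Hence
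\[
(i-C)\|a^{*(k-1)}h^*\xi_i\|^2 \le \|x_Q^*a^{*(k-1)}h^*\xi_i\|^2 \le C.
\]
Lemma~\ref{lem:loc} now gives a non-zero ghost $\xi$ in a limit module, with $h^*\xi=0$. The row $h$ is $\partial$-stable, so by Lemma~\ref{lem:central}(b), $\xi$ lives in a summand killed by $\ff$. This contradicts Theorem~\ref{thm:ghost}.
\end{proof}

\section{Proof of the main theorem} \label{s:proof}

We return to the setting of \S\ref{ss:step}. Until \S\ref{ss:end}, all modules are multigraded, and the modules called $M$ are killed by $f$.

\subsection{Coherence}

\begin{proposition} \label{prop:coh}
Suppose $R$ is finitely generated and $M$ is finitely presented. Then $\Tor_2^A(M,\bC)$ is generically finitely generated, and $\Theta_1(M)=0$ for every generic family.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:flat}(a), we can replace $M$ by the cokernel of $G$. In each multidegree with $Q$-degree $\ge n_0$, the matrix $Z$ of Corollary~\ref{cor:fiber} generically generates $\ker G$. Indeed, otherwise take a splitting $(b',\sigma)$ of $\im Z$ with $b' \ne 0$. Then $b'-\sigma$ is non-zero on $\ker G$, and remains so at some point where $b \ne 0$, contradicting the corollary.

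Write $P=Q \oplus T$. The part of $G$ in $Q$-degrees $<n_0$ is a map of finitely generated free $R \otimes \Sym(T)$-modules, to which $\rH(d,\ell-1)$ applies. We can therefore add finitely many columns to $Z$ so that the complex formed by $Z$ and $G$ is generically exact, and is exact at most points of any generic family.
\end{proof}

\subsection{Torsion along the vertex}

\begin{proposition} \label{prop:tors}
Let $R$ be any domain, and let $M$ be finitely presented. There is an $n_1$ such that any submodule of $M$ that is generically killed by a power of $Q$ vanishes generically in $Q$-degrees $\ge n_1$.
\end{proposition}

\begin{proof}
First suppose $R$ is finitely generated. Each $D_{Q_j}M$ is killed by $f$, and is generically finitely presented, since $D_{Q_j}$ is exact and takes a free module to the tensor product of $A$ with a finitely generated $R$-module. Consider the map $M \to \bigoplus_j D_{Q_j}M$ adjoint to multiplication. By Proposition~\ref{prop:coh} for its cokernel, its image is generically finitely presented, so its kernel is generically finitely generated. This kernel is the largest submodule killed by $Q$, so it is generically bounded in $Q$-degree. The same bound then holds for the $Q$-power torsion.

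In general, $M$ is the base change of a module over a finitely generated subalgebra $R_1$. Let $N$ be the quotient of that module by its torsion, and then by its $Q$-power torsion. It is enough to show that the base change of $N$ generically has no submodule killed by $Q$. Put $U=\bC^{d|d}$, and let $\widetilde{U} \supset U$. By Lemma~\ref{lem:nil}(a,b), no non-zero element of $N(\widetilde{U})$ is killed by $Q(U)$. Thus
\[
N(\widetilde{U}) \to Q(U)^* \otimes N(\widetilde{U})
\]
is injective. Fix a multidegree, take $\widetilde{U}$ large, and localize at the nilradical of $R_1(\widetilde{U})$. By Proposition~\ref{prop:min}, we obtain an injective map between finitely generated free modules over an artinian local superring. Such a map is split, so it remains injective over the corresponding localization of $R(\widetilde{U})$. The claim follows from Lemma~\ref{lem:nil}(b).
\end{proof}

\subsection{The end of the induction} \label{ss:finish}

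\begin{proposition} \label{prop:step}
The statement $\rH(d,\ell,\delta)$ holds.
\end{proposition}

\begin{proof}
We verify the conditions of Lemma~\ref{lem:normal}. For (G1) we can assume $M$ is finitely presented. Let $N_1 \subset N_2 \subset \cdots$ be finitely generated submodules. Put $U=\bC^{d|d}$, and let $R'$ be the quotient of $\Sh_UR$ by its nilpotent rows. For each even weight vector $x_0$ in a basis of the $Q_j(U)$, base change to $R'$ and adjoin $z=1/x_0$. By \eqref{eq:local}, the resulting module is killed by $\phi+z\rho$, which has order $\delta-1$. So there is a $\nu_0$ beyond which all these chains are generically constant.

Let $\nu \ge \nu_0$, and let $H$ be the quotient of $N_\nu/N_{\nu_0}$ by its torsion. For large $\widetilde{U} \supset U$, there is a non-nilpotent $h \in R(\widetilde{U})$ such that $hx_0^n$ carries $H(\widetilde{U})$ into its product with the nilradical of $R(\widetilde{U})$, for some $n$. As $H(\widetilde{U})$ is finitely generated and $h$ is a non-zerodivisor on it, $x_0$ acts nilpotently. By Lemma~\ref{lem:nil}(a,b), a power of $Q$ kills $H$. Proposition~\ref{prop:tors}, applied to $M/N_{\nu_0}$, now shows that the chain is generically constant beyond $\nu_0$ in all $Q$-degrees $\ge n_1$. In the remaining degrees it stabilizes by $\rH(d,\ell-1)$. This proves (G1), and hence (G2).

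For (G3), Proposition~\ref{prop:coh} now gives $\Theta_1(M)=0$ for all finitely generated $M$. Let $a \ge 2$, and suppose $\Theta_{a-1}$ vanishes on all of them. Then $\Theta_a(P \otimes M) \to \Theta_a(PM)$ is surjective. So is $\Theta_a(PM) \to \Theta_a(M)$, since $\Theta_a(M/PM)=0$ by Proposition~\ref{prop:zero} and the Koszul complex. Let $F_\bullet$ be a multigraded resolution of $M$ as in (G2). We have shown that, for most $i$, the $a$th homology of $F_\bullet(p_i)$ equals its product with $P$. It vanishes by Nakayama's lemma.
\end{proof}

\subsection{Conclusion} \label{ss:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Propositions~\ref{prop:zero}, \ref{prop:infty} and~\ref{prop:step} prove $\rH(d,\ell)$ for all $d$ and $\ell$, by induction on $d$, then $\ell$, then $\delta$. Property (G1) with $R=\bC$ is the theorem over $\bC$. Over another field of characteristic zero, a strictly increasing chain of finitely generated submodules of a finitely generated free module is defined over a countable subfield. This subfield embeds in $\bC$, and the chain remains strictly increasing there.
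\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:syz}]
Let $B$ be the coordinate ring of $X$. The module $\Tor_a^{\Sym(P)}(B,\bC)$ is a subquotient of $\bigwedge^a(P) \otimes B$, so it is finitely generated. It is killed by $P$, so it has finite length. Its formation commutes with evaluation on $V$. The same argument applies over any field of characteristic zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cat}]
By Schur--Weyl duality, the category in (a) is that of $\Sym(\Sym^d)$-modules \cite{expos}. For (b), the enveloping algebra has a filtration whose associated graded is a finitely generated tca. Part (c) follows from \cite[\S 4.2]{brauer}, where it is shown that a triangular category is noetherian if its upwards category is.
\end{proof}

\end{document}
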